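\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ex}[3]{{}^{#1}{#2}^{#3}}

\begin{document}

\title{A short proof of the quadratic bound for curves intersecting at most once}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent {\bf Abstract.}
We give an elementary proof that a closed orientable surface of genus $g \ge 1$ carries fewer than $720 g^2$ pairwise non-homotopic, essential, simple closed curves that meet at most once in pairs.
This implies Greene's bound of order $g^2 \log g$ and recovers the quadratic growth established by Aougab and Gaster.
The proof is a dimension count on paths in a trivalent graph.
The method also gives the optimal order $g^{k+1}$ when $k$ intersections are allowed.

\section{Introduction.}

Let $S_g$ denote the closed, connected, oriented surface of genus $g \ge 1$.
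A {\em $k$-system} on $S_g$ is a set of essential simple closed curves, no two of which are homotopic or share more than $k$ points.
Juvan, Malni{\v c}, and Mohar showed that its size is bounded in terms of $g$ and $k$ \cite{jmm}, and the problem is to find the order of growth in $g$.
For $k=1$, there are examples of quadratic size \cite{aougab, mrt}.

The first polynomial upper bound is due to Przytycki.
He solved the analogous problem for arcs by a hyperbolic area argument, and he deduced that a 1-system has size $\lesssim g^3$ \cite[Theorems 1.2 and 1.4]{przytycki}.
(We write $\lesssim$ for an inequality up to an absolute constant factor, and $\lesssim_k$ if the factor may depend on $k$.)
Aougab, Biringer, and Gaster saved a factor of $(\log g)^2$ \cite{abg}.
Greene then reached $\lesssim g^2 \log g$ by cutting along a random set of curves and applying the theorem on arcs \cite[Theorem 1]{greene1}.
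Recently, Aougab and Gaster removed the logarithm, obtaining the bound $2016|\chi|^2 + 338|\chi|$ in terms of the Euler characteristic \cite{ag}.
They carry out an intricate version of Przytycki's area argument on a nearly pinched hyperbolic surface.

We prove the following form of these results without using hyperbolic geometry, probability, or any bound for arcs:

\begin{thm}
\label{thm: main}
Every 1-system $\Gamma$ on $S_g$ satisfies $|\Gamma| < 720 g^2$.
In particular, $|\Gamma| \lesssim g^2 \log g$ for $g \ge 2$.
\end{thm}

To prove it, we remove a disk from the surface and push the curves onto a trivalent graph with $6g-3$ edges.
A path in this graph can be lengthened by an edge at each end in four ways, and we call it {\em full} if all four extensions appear in curves of $\Gamma$.
Linear algebra shows that there are no more curves than full paths, up to a linear error (Lemma \ref{lem: dimension}).
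On the other hand, at most five full paths have a given first and last edge (Theorem \ref{thm: five}).
Theorem \ref{thm: main} follows by counting pairs of edges.
Section \ref{sec: main} contains the whole proof.
Section \ref{sec: extend} extends it to $k$-systems.

Several of the ingredients have antecedents.
Reading intersections from shared subwords, as in Lemma \ref{lem: cross}, is classical \cite{bs, cl}.
Full paths are the strong bispecial factors that appear in Cassaigne's work on the complexity of words \cite{cassaigne}, and the linear relations behind Lemma \ref{lem: dimension} are familiar from the study of invariant measures on subshifts; see, for instance, \cite[\S 6.2]{bce}.
The idea of choosing between two continuations in order to force an intersection comes from Przytycki's treatment of slits \cite[Lemmas 2.5 and 2.6]{przytycki}, which also underlies \cite{ag}.
Here we make that choice at both ends of a path, and the dimension count removes the need to anchor the curves at a puncture or a cut.

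\section{The main argument.}
\label{sec: main}

We first encode the curves by paths.
Let $\Gamma$ be a $k$-system on $S_g$; in proving upper bounds, we may assume that it is finite.
Remove a small open disk that misses its curves.
The remaining surface $\Sigma$ is a regular neighborhood of a trivalent graph $G$, possibly with loops and multiple edges.
Since $\chi(G) = 1-2g$, the graph has $6g-3$ edges, and so it has $n = 12g-6$ directed edges.

A {\em path} $w$ is a walk along $|w| \ge 1$ directed edges of $G$ that never backtracks; it may repeat edges.
Its initial and terminal subpaths are its {\em prefixes} and {\em suffixes}.
At either end, $w$ can be extended by exactly two edges.
We label the one on the left of $w$ by $+$ and the one on the right by $-$:
\begin{center}
\begin{picture}(160,46)
\put(40,22){\vector(1,0){44}}
\put(80,22){\line(1,0){40}}
\put(40,22){\line(-3,2){24}}
\put(40,22){\line(-3,-2){24}}
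\put(120,22){\line(3,2){24}}
\put(120,22){\line(3,-2){24}}
\put(76,28){$w$}
\put(4,36){$+$}
\put(4,3){$-$}
\put(148,36){$+$}
\put(148,3){$-$}
\end{picture}
\end{center}
For signs $x$ and $y$, write $\ex{x}{w}{}$, $w^y$, and $\ex{x}{w}{y}$ for the extensions of $w$ at its beginning, at its end, and at both.

Orient each $\gamma \in \Gamma$.
It is homotopic in $\Sigma$ to a closed walk in $G$ without backtracking.
Repeating this walk gives a bi-infinite sequence of directed edges, the {\em itinerary} of $\gamma$.
An essential simple closed curve is not a proper power \cite[Proposition 1.4]{fm}.
Hence the length $\ell(\gamma)$ of the walk is the least period of the itinerary, and the itineraries of different curves are not shifts of one another.
An {\em occurrence} of a path $w$ in $\gamma$ is a position, taken modulo $\ell(\gamma)$, at which $w$ appears in the itinerary.
If there is one, then $\gamma$ {\em contains} $w$; we allow $|w| > \ell(\gamma)$.
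The path $w$ is {\em full} if each of the four paths $\ex{x}{w}{y}$ is contained in some curve of $\Gamma$.

A {\em crossing} of $\alpha, \beta \in \Gamma$ {\em along} a path $c$ consists of an occurrence of $\ex{-a}{c}{a}$ in $\alpha$ and an occurrence of $\ex{a}{c}{-a}$ in $\beta$, for some sign $a$.
Thus, the two curves merge, follow $c$, and separate having exchanged sides.

\begin{lem}
\label{lem: cross}
No curve of $\Gamma$ crosses itself, and distinct curves $\alpha, \beta \in \Gamma$ have at most $|\alpha \cap \beta|$ crossings in total.
\end{lem}

\begin{proof}
The universal cover of $\Sigma$ is a thickened planar tree.
Each lift of a curve stays within bounded distance of a unique line in the tree, and this line spells its itinerary.
Given a crossing of $\alpha$ and $\beta$ along $c$, choose a lift $\tilde c$.
The two occurrences determine lines $A$ and $B$ through $\tilde c$, along with corresponding lifts $\tilde \alpha$ and $\tilde \beta$.
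We have $A \cap B = \tilde c$, and the two ends of $B$ recede from $A$ on opposite sides.
Therefore, $\tilde \alpha$ and $\tilde \beta$ are distinct and have a point in common.
As $\alpha$ is simple, it follows that $\alpha \ne \beta$.
As both curves are simple, the image of the common point in $\alpha \cap \beta$ determines the pair $(\tilde \alpha, \tilde \beta)$ up to a deck transformation.
It thus determines $(A,B)$ up to a deck transformation, and hence the crossing.
\end{proof}

The next result reduces the count of curves to a count of paths:

\begin{lem}
\label{lem: dimension}
If there are $F < \infty$ full paths, then $|\Gamma| \le 2n + F$.
\end{lem}

\begin{proof}
Let $N_\gamma(w)$ denote the number of occurrences of $w$ in $\gamma$.
A long enough piece of the itinerary of $\gamma$ is contained in no other curve, so the functions $N_\gamma$ span a real vector space of dimension $|\Gamma|$.
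Every occurrence extends uniquely at either end, so every $\mu$ in this space satisfies
\[
\mu(w) = \mu(w^+) + \mu(w^-) = \mu(\ex{+}{w}{}) + \mu(\ex{-}{w}{}).
\]

Impose the $2n+F$ linear conditions that $\mu$ vanish on the $2n$ paths of length two, and on $\ex{+}{w}{+}$ for each full path $w$.
It suffices to show that they force $\mu = 0$, which we do by induction on length.
Certainly $\mu$ vanishes on paths of length at most two.
Every longer path has the form $\ex{x}{w}{y}$.
For fixed $w$, the $2 \times 2$ matrix $\big( \mu(\ex{x}{w}{y}) \big)_{x,y}$ has zero row and column sums, by induction.
It also has a zero entry: we imposed one if $w$ is full, and otherwise some $\ex{x}{w}{y}$ is contained in no curve.
Hence the matrix is zero.
\end{proof}

To count full paths, we show that two of them with the same end edges can be extended so as to cross at both ends:

\begin{lem}
\label{lem: ends}
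Let $u \ne v$ be full paths with the same first edge and the same last edge.
Let $p$ be their longest common prefix and $s$ their longest common suffix.
Then there are signs $a$ and $b$ such that
\begin{enumerate}
\item $\ex{-a}{u}{-b}$ begins with $\ex{-a}{p}{a}$ and ends with $\ex{b}{s}{-b}$, and
\item $\ex{a}{v}{b}$ begins with $\ex{a}{p}{-a}$ and ends with $\ex{-b}{s}{b}$.
\end{enumerate}
\end{lem}

\begin{proof}
Exchanging $u$ and $v$ just negates the signs, so assume that $|u| \ge |v|$.
Then $p$ and $s$ are shorter than $u$.
Define $a$ and $b$ by the condition that $u$ begins with $p^a$ and ends with $\ex{b}{s}{}$.
This gives (1).
By the maximality of $p$ and $s$, the path $v^{-a}$ begins with $p^{-a}$, and $\ex{-b}{v}{}$ ends with $\ex{-b}{s}{}$.
This gives (2), unless $a=b$ and $v$ equals $p$ or $s$.

In that case, take a curve $\alpha$ containing $\ex{-a}{u}{-a}$.
By (1), it contains both $\ex{-a}{p}{a}$ and $\ex{a}{s}{-a}$.
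If $v=p$, then the former ends with $\ex{-a}{s}{a}$.
If $v=s$, then the latter begins with $\ex{a}{p}{-a}$.
Either way, $\alpha$ crosses itself, contrary to Lemma \ref{lem: cross}.
\end{proof}

In a 1-system, the two crossings supplied by Lemma \ref{lem: ends} must coincide.
They can do so when a path wraps around a curve, but this leaves room for very few paths:

\begin{thm}
\label{thm: five}
If $\Gamma$ is a 1-system, then at most five full paths have a given first edge and a given last edge.
\end{thm}

\begin{proof}
Let $W$ be the set of these paths.
A {\em fork} of $W$ is the longest common prefix of two distinct members.
If $p$ is a fork and $u \in W$ begins with $p^a$, then we say that $u$ {\em turns} at $p$ with sign $a$.
We claim that in this situation,
\begin{equation}
\label{eq: fork}
\tag{$*$}
\text{$u$ ends with $\ex{-a}{p}{}$, and some curve $\beta \in \Gamma$ contains $\ex{a}{p}{-a}$.}
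\end{equation}
Indeed, one of the two members that define $p$, call it $v$, does not begin with $p^a$.
Thus $p$ is the longest common prefix of $u$ and $v$, and Lemma \ref{lem: ends} applies, necessarily with the same sign $a$.
Curves containing $\ex{-a}{u}{-b}$ and $\ex{a}{v}{b}$ cross along both $p$ and $s$.
By Lemma \ref{lem: cross}, these crossings coincide.
Hence $s=p$ and $b=-a$, which proves \eqref{eq: fork}.

Next, no $u \in W$ turns twice with the same sign.
Suppose that it turns with sign $a$ at forks $p$ and $q$, where $d = |q|-|p| > 0$.
By \eqref{eq: fork}, $u$ ends with both $\ex{-a}{p}{}$ and $q$, so $q$ ends with $\ex{-a}{p}{}$.
Therefore, $\ex{-a}{p}{a}$ appears twice in $\ex{-a}{u}{}$, at positions $d$ apart.
A curve containing $\ex{-a}{u}{}$ has at most one crossing with the curve $\beta$ from \eqref{eq: fork}, so these two appearances are the same occurrence in it.
That is, $d$ is a period of its itinerary.
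The edge that follows $\ex{-a}{u}{}$ in any such curve thus repeats the edge of $u$ that lies $d$ places earlier.
Hence only one of $\ex{-a}{u}{+}$ and $\ex{-a}{u}{-}$ is contained in a curve, although $u$ is full.

Finally, record for each $u \in W$ the signs of its turns, in order.
Distinct members have distinct records: these agree until the longest common prefix is reached, and there either the two paths turn with opposite signs, or one turns and the other stops.
The only records without a repeated sign are $\varnothing$, $(+)$, $(-)$, $(+,-)$, and $(-,+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorem \ref{thm: five}, there are at most $5n^2$ full paths.
Lemma \ref{lem: dimension} gives $|\Gamma| \le 2n + 5n^2 < 5(n+6)^2 = 720 g^2$.
\end{proof}

\section{Extending the argument.}
\label{sec: extend}

Lemmas \ref{lem: cross}, \ref{lem: dimension}, and \ref{lem: ends} hold for any $k$-system, so a substitute for Theorem \ref{thm: five} will yield:

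\begin{thm}
\label{thm: main 2}
For $k \ge 1$, every $k$-system $\Gamma$ on $S_g$ satisfies $|\Gamma| \lesssim_k g^{k+1}$.
\end{thm}

Greene obtained bounds of order $g^{3k-1} \log g$ in \cite[Theorem 4]{greene1} and $g^{k+1} \log g$ in \cite[Theorem 3]{greene2}.
He also constructed $k$-systems of size $\gtrsim_k g^{k+1}$ and conjectured that this order is optimal \cite[Proposition 4 and Conjecture 1]{greene2}.
Theorem \ref{thm: main 2} confirms the conjecture.
Aougab and Gaster state in \cite{ag} that they expect their method to give this bound as well.

Fix a $k$-system $\Gamma$ with $k \ge 1$.
The first lemma controls wrapping and nesting.

\begin{lem}
\label{lem: nest}
Let $u$ be a full path.
\begin{enumerate}
\item[(a)] If $\alpha \in \Gamma$ contains $\ex{x}{u}{x}$ for some sign $x$, then $\ell(\alpha) \ge |u|$.
\item[(b)] Among the full paths with the same first and last edges as $u$, at most $2k$ are proper prefixes of $u$, and at most $2k$ are proper suffixes of $u$.
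\end{enumerate}
\end{lem}

\begin{proof}
(a) Otherwise, let $c$ be the prefix of $u$ of length $|u| - \ell(\alpha)$.
By periodicity, the prefix and suffix of $\ex{x}{u}{x}$ of length $|c|+2$ are equal, so both are $\ex{x}{c}{x}$.
Then $\ex{-x}{u}{-x}$ begins with $\ex{-x}{c}{x}$ and ends with $\ex{x}{c}{-x}$, and a curve containing it crosses itself.

(b) Fix a sign $a$.
Let $v_1,\dots,v_m$ be those prefixes in question for which $u$ begins with ${v_i}^a$, with $v_1$ the shortest.
For each $i$, there is a path $s_i$ such that $\ex{-a}{v_i}{a}$ ends with $\ex{-a}{s_i}{a}$ and $\ex{a}{v_1}{-a}$ ends with $\ex{a}{s_i}{-a}$.
For $i=1$, take $s_1 = v_1$.
For $i>1$, apply Lemma \ref{lem: ends} to $v_i$ and $v_1$: here $p = v_1$, so its part (2) forces $b=-a$.
Curves containing $\ex{-a}{u}{-a}$ and $\ex{a}{v_1}{-a}$ therefore cross along $s_1,\dots,s_m$.
These crossings end at different positions in $u$, so they are distinct, by (a).
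Hence $m \le k$ for either sign.
The statement about suffixes follows by reversing all of the curves.
\end{proof}

Call a nonempty set of full paths {\em separated} if its members have the same first edge and the same last edge, and none is a prefix or a suffix of another.
Define its forks as before.
If $p$ is a fork of a separated set, then both $p^+$ and $p^-$ are prefixes of members.
In particular, $p$ is itself full, so we can pass to forks repeatedly.
The second lemma limits this process.

\begin{lem}
\label{lem: chain}
Let $W_0,\dots,W_r$ be separated sets, with last edges $e_0,\dots,e_r$, such that each $W_{j+1}$ consists of forks of $W_j$.
Then $|\{e_0,\dots,e_r\}| \le k$ and $r \le k$.
\end{lem}

\begin{proof}
Assume that $r \ge 1$, and choose $p \in W_r$.
Choose $u_{r-1}, v_{r-1} \in W_{r-1}$ beginning with $p^+$ and $p^-$, respectively, and continue downwards as follows.
Given distinct $u_j, v_j \in W_j$, let $s_j$ be their longest common suffix.
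Since $W_j$ is separated, they end with $\ex{b_j}{s_j}{}$ and $\ex{-b_j}{s_j}{}$, respectively, for some sign $b_j$.
If $j>0$, choose $u_{j-1}, v_{j-1} \in W_{j-1}$ beginning with ${u_j}^{-b_j}$ and ${v_j}^{b_j}$.
These are distinct, as they still begin with $p^+$ and $p^-$.

Curves containing $\ex{-}{u_0}{-b_0}$ and $\ex{+}{v_0}{b_0}$ cross along $p, s_{r-1},\dots,s_0$, whose last edges are $e_r,\dots,e_0$.
Crossings along different paths are distinct, which proves the first inequality.
Curves containing $\ex{-}{u_0}{-}$ and $\ex{+}{v_0}{+}$ cross along $p$ and along $s_j$ for $1 \le j < r$.
These $r$ crossings end at different positions in $u_0$, so they are distinct by Lemma \ref{lem: nest}(a).
This proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main 2}]
Let $X$ be any finite, nonempty set of full paths with given first and last edges.
Color each member by the pair consisting of the number of its proper prefixes in $X$ and the number of its proper suffixes in $X$.
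Each color class is separated, and by Lemma \ref{lem: nest}(b) there are at most $C = (2k+1)^2$ colors.
Let $W_0$ be a largest class, so that $|X| \le C|W_0|$.

Suppose that we have found $W_0,\dots,W_j$ as in Lemma \ref{lem: chain}, and that $|W_j| \ge 2$.
The prefixes of members of $W_j$ form a binary tree with $|W_j|$ leaves, so $W_j$ has $|W_j|-1 \ge |W_j|/2$ forks.
Give weight $1/(2k)$ to each edge in $\{e_0,\dots,e_j\}$ and weight $1/(2n)$ to every other directed edge.
The weights sum to at most $1$, by Lemma \ref{lem: chain}.
Hence there is an edge $e_{j+1}$ such that the proportion of forks ending in $e_{j+1}$ is at least its weight.
Color these forks as we colored $X$, and let $W_{j+1}$ be a largest class.
Then $|W_j| \le 4Ck|W_{j+1}|$ if $e_{j+1}$ repeats an earlier edge, and $|W_j| \le 4Cn|W_{j+1}|$ if it is new.

By Lemma \ref{lem: chain}, the process reaches a set of size one after at most $k$ steps, of which at most $k-1$ introduce a new edge.
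Therefore, $|X| \le C(4Ck)^k n^{k-1}$.
Summing over the $n^2$ choices of first and last edges shows that there are $\lesssim_k n^{k+1}$ full paths, and Lemma \ref{lem: dimension} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aougab}
T. Aougab, {\em Constructing large $k$-systems on surfaces}, Topology Appl. {\bf 176} (2014), 1--9.

\bibitem{abg}
T. Aougab, I. Biringer, and J. Gaster, {\em Packing curves on surfaces with few intersections}, Int. Math. Res. Not. IMRN (2019), no. 16, 5205--5217.

\bibitem{ag}
T. Aougab and J. Gaster, {\em From arcs to curves: quadratic growth of 1-systems}, arXiv:2508.05555, version of November 2026.

\bibitem{bce}
V. Berth\'e, P. Cecchi-Bernales, and B. Espinoza, {\em Continuous eigenvalues of minimal subshifts via $S$-adic representations and coboundaries}, arXiv:2602.04833.

\bibitem{bs}
J. S. Birman and C. Series, {\em An algorithm for simple curves on surfaces}, J. London Math. Soc. (2) {\bf 29} (1984), 331--342.

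\bibitem{cassaigne}
J. Cassaigne, {\em Complexit\'e et facteurs sp\'eciaux}, Bull. Belg. Math. Soc. Simon Stevin {\bf 4} (1997), 67--88.

\bibitem{cl}
M. Cohen and M. Lustig, {\em Paths of geodesics and geometric intersection numbers. I}, Combinatorial group theory and topology, Ann. of Math. Stud. {\bf 111}, Princeton Univ. Press, 1987, 479--500.

\bibitem{fm}
B. Farb and D. Margalit, {\em A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{greene1}
J. E. Greene, {\em On curves intersecting at most once}, arXiv:1807.05658.

\bibitem{greene2}
J. E. Greene, {\em On curves intersecting at most once, II}, arXiv:1811.01413.

\bibitem{jmm}
M. Juvan, A. Malni{\v c}, and B. Mohar, {\em Systems of curves on surfaces}, J. Combin. Theory Ser. B {\bf 68} (1996), 7--22.

\bibitem{mrt}
J. Malestein, I. Rivin, and L. Theran, {\em Topological designs}, Geom. Dedicata {\bf 168} (2014), 221--233.

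\bibitem{przytycki}
P. Przytycki, {\em Arcs intersecting at most once}, Geom. Funct. Anal. {\bf 25} (2015), 658--670.

\end{thebibliography}

\end{document}
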